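\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{ALtheorem}{Abresch-Langer Theorem}
\newtheorem*{ALconjecture}{Conjecture}
\newtheorem*{singtheorem}{Singularity Theorem}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\bn}{{\boldsymbol\nu}}
\newcommand{\hmn}{h_{m,n}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}

\title[Abresch-Langer curves and singularities]{The Saddle Point Property of
Abresch-Langer Curves and the Singularities of Locally Convex Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the final behaviour of every closed locally convex curve under the
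curve shortening flow. Either it shrinks to a point and becomes self-similar, or
its curvature blows up at the exact rate $\sqrt{\log|\log(T-t)|/(T-t)}$, with an
explicit profile. Angenent and Vel\'azquez found this rate for symmetric
cardioids. We deduce a sharp and global form of the saddle point property
conjectured by Abresch and Langer and proved by Au. It holds for all regular
parallel curves, and the singular limit has exactly $n$ cusps of known shape.
Among symmetric curves, those asymptotic to an Abresch-Langer curve form
precisely the common boundary of the round and the singular futures. Without
symmetry, and for rotation index at least two, the singular future is open and
dense.
\end{abstract}

\maketitle

Let $\gamma_0$ be a smooth closed plane curve with positive curvature and
rotation index $m$; we call such a curve locally convex. We study the curve
shortening flow
\begin{equation}\label{flow}
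\gamma_t=-\kappa\bn,\qquad \gamma(\cdot,0)=\gamma_0,
\end{equation}
on its maximal interval $[0,T)$, where $\bn$ is the outward normal. Embedded
curves shrink to round points, by Gage-Hamilton \cite{GH} and Grayson \cite{Gr}.
A curve with self-intersections may instead lose a loop. The singularity is of
type~I if $\kappa_{\max}\sqrt{T-t}$ stays bounded, and of type~II otherwise.
Angenent \cite{An3} showed that for locally convex curves the former is
asymptotically self-similar, while the latter resembles a grim reaper along a
sequence of times. Angenent and Vel\'azquez \cite{AV} obtained the exact type~II
rate and the shape of the cusp for a class of cardioids, under symmetry and
monotonicity hypotheses on the curvature; see \cite{AI} for a related Dirichlet
problem. In general, several self-intersections can vanish into one singular
point \cite{A+}. Angenent, Sesum and Sun \cite{ASS} recently proved that the
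limit of a primitive curve has no doubled arcs.

We parametrize by the normal angle $\theta\in\mathbb R/2m\pi\mathbb Z$, so that
$\bn=\bn(\theta)=(\cos\theta,\sin\theta)$, and use the support function
$h=\langle\gamma,\bn\rangle$. Then
$\gamma=h\,\bn(\theta)+h'\,\bn(\theta+\pi/2)$ and $h''+h=1/\kappa$. Up to
scale, the contracting self-similar curves are given by the positive solutions of
$h''+h=1/h$. The constant $1$ gives the $m$-circle, and the others are described
in \cite{AL}.

\begin{ALtheorem}
Each nonconstant positive solution of $h''+h=1/h$ is periodic, with two critical
points per period. As its maximum increases from $1$ to $\infty$, its least
period decreases strictly from $\sqrt2\,\pi$ to $\pi$.
\end{ALtheorem}

Thus for $1/2<m/n<1/\sqrt2$ there is a unique even solution $\hmn$ with least
period $P=2m\pi/n$ and maximum at $0$. It supports the curve $\gamma_{m,n}$,
which is multiply covered if $m$ and $n$ have a common factor. For coprime $m,n$,
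Abresch and Langer proposed the following.

\begin{ALconjecture}
For small $|\varepsilon|$, the flow from $\gamma_{m,n}+\varepsilon\bn$ is
asymptotic to the $m$-circle if $\varepsilon>0$, and to a singular curve with
$n$ cusps if $\varepsilon<0$.
\end{ALconjecture}

Au \cite{Au} proved this, showing in the second case that the leaves disappear
and the curvature blows up. His solution was improved by Chou and Wang
\cite{CW}. The stability of closed self-similar curves is studied in
\cite{EW,W}, and Baldauf and Sun \cite{BS} constructed piecewise flows, with
small jumps, whose singularities are embedded circles or of type~II.

Our improvement rests on the following result, which assumes nothing beyond local
convexity. Write $\Lambda(s)=\log\log(1/s)$.

\begin{singtheorem}
For every locally convex $\gamma_0$, exactly one of the following holds.
\begin{enumerate}
\item[(I)] The curve shrinks to a point $p$, and $(\gamma-p)/\sqrt{2(T-t)}$
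converges smoothly to the $m$-circle or to a rotation of some $\gamma_{m,n}$.
\item[(II)] There is a nonempty finite family of disjoint intervals
$I=[\alpha_I,\alpha_I+N_I\pi]$, with $N_I$ a positive integer, such that,
uniformly in $\theta$ as $t\to T$,
\[
\sqrt{\frac{T-t}{\Lambda(T-t)}}\;\kappa(\theta,t)\longrightarrow
\begin{cases}|\sin(\theta-\alpha_I)|,&\theta\in I,\\
0,&\theta\notin\bigcup I.\end{cases}
\]
Off these intervals the curve converges smoothly to regular arcs, and each $I$
collapses to a point $p_I$. Both arcs of the limit curve ending at $p_I$ are
graphs over the line through $p_I$ normal to $\bn(\alpha_I)$. At distance $x$
from $p_I$ along that line, each has height
\[
\Big(\frac{N_I\pi}{4}+o(1)\Big)\frac{x}{\Lambda(x)}\qquad(x\to0).
\]
The two arcs form a cusp if $N_I$ is odd, and leave in opposite directions if
$N_I$ is even.
\end{enumerate}
\end{singtheorem}

Let $\cX$ be the set of locally convex curves of index $m$ whose support
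functions have period $P$. Sets of curves carry the smooth topology. The parallel
curve $\gamma_{m,n}+\varepsilon\bn$ is regular and locally convex for the whole
range $\varepsilon>-1/\max\hmn$.

\begin{maintheorem}
In {\rm(a)--(c)}, let $m,n$ be coprime with $1/2<m/n<1/\sqrt2$.
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$, the flow from
$\gamma_{m,n}+\varepsilon\bn$ shrinks to the origin and is asymptotic to the
$m$-circle.
\item[(b)] For every $\varepsilon\in(-1/\max\hmn,0)$, it satisfies {\rm(II)}
with exactly $n$ intervals, each of length $\pi$. Thus
$\kappa_{\max}\sim\sqrt{\Lambda(T-t)/(T-t)}$, and the limit curve has exactly
$n$ cusps, each of the shape $y=\pm(\pi/4+o(1))\,x/\Lambda(x)$.
\item[(c)] $\cX$ is the disjoint union of the set $\cC$ of curves that behave as
in {\rm(a)}, the set $\cK$ of curves that behave as in {\rm(b)}, and the set
$\cS$ of curves asymptotic to a rotation of $\gamma_{m,n}$. The sets $\cC$ and
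$\cK$ are open in $\cX$, and $\partial\cC=\cS=\partial\cK$.
\item[(d)] For every $m\ge2$, {\rm(II)} holds on an open dense subset of all
locally convex curves of index $m$.
\end{enumerate}
\end{maintheorem}

To our knowledge the Singularity Theorem, the asymptotics in (b) for the whole
range, and (c) and (d) are new in this generality. We have not had access to the
full text of \cite{CW}, and claim no priority for the enlargement of the range of
$\varepsilon$ by itself.

In \S1 we set up the equations and the rescaling. In \S2 we treat curves that
shrink to a point and prove (a). In \S3 we reduce (b) to the Singularity Theorem,
whose proof is completed in \S4 and \S5. Parts (c) and (d) are proved in \S6.

\section{Formulation and Normalization}

The flow is equivalent to $h_t=-\kappa$, and
$\kappa_t=\kappa^2(\kappa''+\kappa)$. Hence $\min\kappa$ is nondecreasing. We
write $\av$ for the average over $\theta$. The algebraic area
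$A(h)=m\pi\av(h/\kappa)$ satisfies $dA/dt=-2m\pi$, and integration by parts gives
\begin{equation}\label{areadiff}
A(h_2)-A(h_1)=m\pi\av\big((h_2-h_1)(1/\kappa_1+1/\kappa_2)\big).
\end{equation}
For $h>0$ we use Firey's entropy \cite{F} in the scale invariant form
\[
\cF(h)=\av\log h-\tfrac12\log\big(A(h)/m\pi\big).
\]
By the Cauchy-Schwarz inequality,
$d\cF/dt=1/\av(h/\kappa)-\av(\kappa/h)\le0$.

The difference of two solutions satisfies $w_t=\kappa_1\kappa_2(w''+w)$. By the
Sturm theorem \cite{An1}, unless $w\equiv0$, its number of zeros is finite for
$t>0$, is nonincreasing, and drops whenever there is a multiple zero.

The quantity $p=\kappa_t/\kappa$ satisfies
$p_t=\kappa^2p''+2\kappa\kappa'p'+2p^2$, so $p\ge-1/(2t)$. This is Hamilton's
Harnack inequality \cite{Ha}. It gives
\begin{equation}\label{harnack}
\sqrt t\,\kappa(\theta,t)\ \text{is nondecreasing in }t,\qquad
\kappa''+\kappa\ge-C_0\quad\text{for }t\ge T/2.
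\end{equation}
The second statement will be combined with an elementary fact. If $f\ge0$ and
$f''+f\ge0$ on an interval $[\theta_1,\theta_2]$ of length $l<\pi$, then
\begin{equation}\label{twopoint}
f\le\frac{\max\{f(\theta_1),f(\theta_2)\}}{\cos(l/2)}
\quad\text{on }[\theta_1,\theta_2].
\end{equation}

By \eqref{harnack}, $\kappa(\theta,T)=\lim_{t\to T}\kappa(\theta,t)$ exists in
$(0,\infty]$. The curve stays bounded and $1/\kappa$ is bounded. So $h$ converges
in $C^1$ to a $C^{1,1}$ function $h(\cdot,T)$ with $h''+h=1/\kappa(\cdot,T)$
almost everywhere. Let $\Sigma$ be the closure of $\{\kappa(\cdot,T)=\infty\}$.

\begin{lemma}\label{blowupset}
Either $\Sigma$ is the whole circle, which happens exactly when the curve shrinks
to a point, or it is a nonempty finite union of disjoint closed intervals of
length at least $\pi$. The map $\gamma(\cdot,T)$ is constant on each component,
and off $\Sigma$ the solution is smooth up to time $T$.
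\end{lemma}

\begin{proof}
Apply \eqref{twopoint} to $\kappa+C_0$. If $\kappa(\cdot,T)$ is finite at two
points less than $\pi$ apart, then $\kappa$ is uniformly bounded between them. So
each point where $\kappa(\cdot,T)=\infty$ lies in an interval of length $\pi$ on
whose interior $\kappa(\cdot,T)=\infty$. Off $\Sigma$, $\kappa$ is locally
bounded above and below, and parabolic regularity applies. In particular
$\Sigma\ne\emptyset$. The rest follows from $|\gamma'|=1/\kappa$.
\end{proof}

Fix a component $I$ of $\Sigma$ and move the origin to $\gamma(I,T)$. If $I$ is
the whole circle, let $\hat I=I$. Otherwise $I=[\alpha,\beta]$, and we let
$\hat I=[\alpha-\delta,\beta+\delta]$, where $\delta\le1/10$ is so small that
$\hat I$ is an arc meeting $\Sigma$ only in $I$. Then $h(\cdot,T)=0$ on $I$. On
$\hat I\setminus I$ we have $h(\cdot,T)>0$, since for instance
\begin{equation}\label{outside}
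h(\theta,T)=\int_\beta^\theta
\frac{\sin(\theta-\vartheta)}{\kappa(\vartheta,T)}\,d\vartheta .
\end{equation}
Normalize by $e^{-\tau}=\sqrt{2(T-t)}$, $X=e^\tau\gamma$, $H=e^\tau h$ and
$k=e^{-\tau}\kappa$. Then $|X|^2=H^2+H'^2$, the arc length is $ds=d\theta/k$, and
\begin{equation}\label{normalized}
H''+H=1/k,\qquad H_\tau=H-k,\qquad k_\tau=k^2(k''+k)-k .
\end{equation}
On $\hat I$ we have
$h(\theta,t)\ge\int_t^T\kappa\ge(T-t)\sqrt{t/T}\,\kappa(\theta,t)$. Hence, on
$\hat I$ and for $t\ge T/2$,
\begin{equation}\label{kH}
ce^{-\tau}\le k\le3H,\qquad \hat k''+\hat k\ge0\quad
\text{where }\hat k=k+C_0e^{-\tau}.
\end{equation}
Here and below $c$ and $C$ are positive constants that may depend on the
solution.

\section{Outward Perturbation}

We begin with arbitrary curves that shrink to a point.

\begin{proposition}\label{typeI}
If the curve shrinks to a point, then {\rm(I)} holds. Moreover
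$\kappa\le C_1/\sqrt{T-t}$ for $t\ge T/2$, where $C_1$ depends only on $m$ and an
upper bound for $(\operatorname{diam}\gamma_0)^2/T$.
\end{proposition}

\begin{proof}
Here $h>0$ and $A=2m\pi(T-t)$, so $\av(H/k)=1$ and $\cF=\av\log H$. Therefore
$\av\log H\le\log(\operatorname{diam}\gamma_0/\sqrt{2T})$ at all times.

For $t\ge T/2$, \eqref{kH} gives $H''+2H\ge1/(3H)+H\ge1$. Integrating, we get for
$0\le l\le1$
\[
H(\theta+l)+H(\theta-l)\ge2\cos(\sqrt2\,l)H(\theta)+1-\cos(\sqrt2\,l)\ge l^2/2 .
\]
So two points of $\{H<\eta\}$ at distance at most $2$ are within $4\sqrt\eta$ of
each other. This set thus has measure at most $C(m)\sqrt\eta$, and the negative
part of $\log H$ has integral at most $C(m)$. On the other hand, if $H$ is
maximal at $\theta_0$, then $H\ge H_{\max}\cos(\theta-\theta_0)\ge H_{\max}/2$
for $|\theta-\theta_0|\le\pi/3$. The entropy bound now bounds $H_{\max}$, and
hence $k$, as claimed.

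By \eqref{kH}, $k''\ge-C$, so $|k'|\le C$. Together with $\av(1/k)=\av H\le C$
this gives $k\ge c$. Thus all derivatives of $k$ and $H$ are bounded. Since
$d\cF/d\tau=-\av((H-k)^2/Hk)$, every limit point solves $H''+H=1/H$. The set of
limit points is connected, and there are finitely many solutions of period
$2m\pi$ up to translation. So all limit points are translates of one solution.

We finish with the reflection argument of Chen and Matano \cite{CM}. The Sturm
theorem, applied to $H(a+\theta,\tau)-H(a-\theta,\tau)$, shows that $H'(a,\tau)$
is identically zero or eventually of one sign. Distinct translates of $\hmn$ have
derivatives of opposite signs at some $a$. So the limit is unique.
\end{proof}

For the rest of this section and in the next, $m,n$ are as in (a)--(c), so that
$\pi<P<\sqrt2\,\pi$. Support functions of curves in $\cX$ are taken about the
centre of symmetry.

\begin{lemma}\label{symmetric}
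A curve in $\cX$ shrinks to a point if and only if $h>0$ for all $t<T$. The point
is then the origin, and the normalized limit is the $m$-circle or a rotation of
$\gamma_{m,n}$. Otherwise $\Sigma$ has exactly $n$ components. They have length
less than $2\pi$ and collapse to distinct points.
\end{lemma}

\begin{proof}
If the curve shrinks to $p$, then $\langle p,\bn\rangle$ has period $P$. So $p=0$
and $h=\int_t^T\kappa>0$. A nonconstant limit has least period $P/l>\pi$ with $l$
an integer, which forces $l=1$.

Otherwise the components of $\Sigma$ have length in $[\pi,P)$, so there is one in
each period. Let $[\alpha,\beta]$ be one of them, and let $p$ be its image. Then
$p\ne0$, for otherwise \eqref{outside} would give
$h(\alpha+P,T)>0=h(\alpha,T)$. So the $n$ rotated copies of $p$ are distinct.
Finally, $h(\alpha,T)+h(\alpha+\pi,T)=0$. If $h(\cdot,T)\ge0$, then $\alpha$ is a
minimum with value $0$, so $h=h'=0$ there and $p=0$. Hence $h$ takes a negative
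value before time $T$.
\end{proof}

Let $\ell=\av\hmn=\av(1/\hmn)$. Then
$A(\hmn+\varepsilon)=m\pi(1+2\ell\varepsilon+\varepsilon^2)$. Call
$\varepsilon>-1/\max\hmn$ admissible if this area is positive. For such
$\varepsilon$, let $h^\varepsilon$ be the solution starting from
$(1+2\ell\varepsilon+\varepsilon^2)^{-1/2}(\hmn+\varepsilon)$. All these
solutions have area $m\pi(1-2t)$, and $h^0=\sqrt{1-2t}\,\hmn$. Parts (i) and
(iii) of the next lemma follow ideas of \cite{Au}.

\begin{lemma}\label{order}
\begin{enumerate}
\item[(i)] $h^\varepsilon(\cdot,t)$ is even and nonincreasing on $[0,P/2]$.
\item[(ii)] If $\varepsilon_1<\varepsilon_2$ are admissible, then
$h^{\varepsilon_2}<h^{\varepsilon_1}$ at $\theta=0$ and
$h^{\varepsilon_2}>h^{\varepsilon_1}$ at $\theta=P/2$, as long as both exist.
\item[(iii)] For small $\varepsilon\ne0$, $h^\varepsilon$ is not asymptotic to a
rotation of $\gamma_{m,n}$.
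\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the maximum principle for $h'$, which vanishes at $0$ and $P/2$.

For (ii), note that admissible values exceed $-\ell$, so the normalizing factor
is strictly decreasing in $\varepsilon$. Hence
$w=h^{\varepsilon_2}-h^{\varepsilon_1}$ initially has $w'>0$ on $(0,P/2)$. By
\eqref{areadiff}, $w$ changes sign at every time. By the Sturm theorem it
therefore has exactly two zeros per period, both of them sign changes. Since $w$
is even, it never vanishes at $0$ or $P/2$.

For (iii), let $f(\varepsilon)=\cF(\hmn+\varepsilon)$. Then $f'(0)=0$ and
$f''(0)=2\ell^2-1-\av\hmn^{-2}$. Expand $\hmn=\sum a_je^{i\xi_j\theta}$ with
$\xi_j=jn/m$ and $a_0=\ell$. From $1/\hmn=\hmn''+\hmn$ we get
$1=\sum(1-\xi_j^2)|a_j|^2$ and $\av\hmn^{-2}=\sum(1-\xi_j^2)^2|a_j|^2$. Thus
\begin{equation}\label{second}
f''(0)=-\sum_{j\ne0}(\xi_j^2-1)(\xi_j^2-2)|a_j|^2<0 .
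\end{equation}
So the entropy starts below $\cF(\hmn)$, and it cannot increase.
\end{proof}

We can now prove (a). For $\varepsilon>0$ and $t<\min\{T,1/2\}$, (i) and (ii)
give
\[
\sqrt{1-2t}\,\min\hmn<h^\varepsilon<\sqrt{1-2t}\,\max\hmn .
\]
Hence $T\le1/2$ and $h^\varepsilon>0$. By Lemma~\ref{symmetric} the curve shrinks
to the origin, and $T=1/2$. For small $\varepsilon$ the limit is the circle, by
(iii). For general $\varepsilon$, choose a small
$\varepsilon_1\in(0,\varepsilon)$. Then
$\max H^\varepsilon<H^{\varepsilon_1}(0,\tau)\to1$, so the limit is again the
circle.

\section{Inward Perturbation}

\begin{proposition}\label{inward}
If $-1/\max\hmn<\varepsilon<0$, the flow from $\gamma_{m,n}+\varepsilon\bn$ does
not shrink to a point.
\end{proposition}

\begin{proof}
A curve that shrinks to a point has positive area, so we may assume that
$\varepsilon$ is admissible. First take $\varepsilon_1\in(\varepsilon,0)$ close
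to $0$. If $h^{\varepsilon_1}$ shrank to a point, Lemma~\ref{order}(ii) would
give $H(0,\tau)>\max\hmn>1$. This excludes the circle, and
Lemma~\ref{order}(iii) excludes the other possible limit. So by
Lemma~\ref{symmetric} there is a first time $t_1$ at which
$h^{\varepsilon_1}(P/2,t_1)=0$. The area is still positive then, so $t_1<1/2$.

If $h^\varepsilon$ shrank to a point, it would be positive on $[0,1/2)$. But
Lemma~\ref{order}(ii) would give $h^\varepsilon(P/2,t_1)<0$.
\end{proof}

By Lemma~\ref{symmetric}, $\Sigma$ now has $n$ components shorter than $2\pi$.
Part (b) will follow once we prove (II) with the components of $\Sigma$ as its
intervals. The same reasoning then gives the partition $\cX=\cC\cup\cS\cup\cK$.

\section{Formation of Singularities}

In this section and the next, $\gamma_0$ is any locally convex curve that does
not shrink to a point. After a rotation, $I=[0,\beta]$ is a component of
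$\Sigma$. We work on $\hat I$, all statements are for large $\tau$, and a dot
denotes $d/d\tau$.

The plan is as follows. The normalized curve consists of nearly parallel sheets
joined by thin loops. The area of a loop ties its length $R$ to its opening angle
$\Delta$ by $\Delta R^2\approx\pi$. The angle closes at a rate of about
$e^{-R^2/2}$. Together these will give $R^2\sim2\log\tau$.

Let $\rho=e^{-|X|^2/2}$ and $d\mu=\rho\,ds$. The arc $\hat I$ is a union of a
fixed number of graphs of slope at most $1$, so
\begin{equation}\label{gauss}
\int(1+|X|)^3e^{-|X|^2/6}\,ds\le C .
\end{equation}
With $w=H-k$ we have $\rho_\tau=-(Hw+H'w')\rho$, $(1/k)_\tau=w''+w$,
$\rho'=-H'\rho/k$ and $(k\rho)'=-w'\rho$. These combine to
\begin{equation}\label{density}
(\rho/k)_\tau=-(k\rho)''-(H-k)^2\rho/k .
\end{equation}
At the ends of $\hat I$ we have $H\ge ce^\tau$, and the unnormalized solution is
smooth. So all boundary terms below are $O(e^{-\tau})$, and
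\begin{equation}\label{mono}
\frac d{d\tau}\int f\,d\mu=-\int f''k\rho\,d\theta-\int f\,(H-k)^2d\mu
+O(e^{-\tau})
\end{equation}
for any fixed smooth $f(\theta)$. This also holds for $f=(\theta-a)_+$, with
$f''=\delta_a$. It is Huisken's formula \cite{Hu} weighted by a function of the
angle, a device used by Neves \cite{N} for Lagrangian flows.

\begin{lemma}\label{flat}
The measure $\mu$ converges weakly on $\hat I$. For every $M$,
$\sup\{H:|X|\le M\}\to0$.
\end{lemma}

\begin{proof}
Taking $f=1+\theta^2$ shows that $\int k\rho\,d\theta=\int k^2d\mu$ and
$\int(H-k)^2d\mu$ are integrable in $\tau$. By \eqref{mono}, $\int f\,d\mu$ then
converges for all smooth $f$. It also follows that $Y=\int H\,d\mu$ is square
integrable in $\tau$. By \eqref{density},
\[
\dot Y=\int\big(H-2k+Hk^2-H(H-k)^2\big)\,d\mu+O(e^{-\tau}),
\]
which is bounded by \eqref{kH} and \eqref{gauss}. Hence $Y\to0$. Finally
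$|\partial_s\log H|=k|H'|/H\le3|X|$. Integrating over an arc of unit length gives
$H\le C(M)\,Y$ wherever $|X|\le M$.
\end{proof}

The polar angle of $X$ is $\varphi=\theta+\arctan(H'/H)$, and
$\varphi'=H/(k|X|^2)>0$. At time $T$ the points of $\hat I\setminus I$ have polar
angles outside the closure of $J=(-\pi/2,\beta+\pi/2)$. So for large $\tau$ each
$\varphi\in J$ is attained at a unique normal angle $\theta(\varphi,\tau)$, and
the corresponding point of $\gamma$ tends to the origin. At fixed $\varphi$,
\begin{equation}\label{radial}
\partial_t|\gamma|=-\kappa|\gamma|/h .
\end{equation}
Hence the area of a sector decreases at a rate equal to the turning of its arc.
Integrating up to time $T$, we obtain for $\varphi_1<\varphi_2$ in $J$
\begin{equation}\label{sector}
\frac12\int_{\varphi_1}^{\varphi_2}|X|^2d\varphi=\int_\tau^\infty
e^{2(\tau-\sigma)}\big(\theta(\varphi_2,\sigma)-\theta(\varphi_1,\sigma)\big)
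\,d\sigma .
\end{equation}

\begin{proposition}\label{sheets}
We have $\beta=N\pi$ with $N$ a positive integer. For each $M\ge1$ and large
$\tau$, the part of the curve in $\{|X|\le M\}$ consists of $N+1$ arcs. They
converge in $C^1$ to a diameter, and $\theta\to i\pi$ on the $i$-th arc,
$0\le i\le N$.
\end{proposition}

\begin{proof}
In this disc $k\le3H\to0$ and $\partial_s^2|X|^2/2=1-kH\ge1/2$. So each component
is $C^1$ close to a diameter. It contains exactly one critical point of $|X|$,
which is nondegenerate and has $|X|=H=o(1)$. These points move continuously, so
their number $N+1$ is eventually constant and independent of $M$. Let
$\vartheta_0<\dots<\vartheta_N$ be their normal angles. By \eqref{gauss},
$\mu-\sqrt{2\pi}\sum\delta_{\vartheta_i}\to0$ weakly. By Lemma~\ref{flat}, each
$\vartheta_i$ has a limit $\vartheta_i^*$. It lies in $I$, because $H\to\infty$
locally uniformly on $\hat I\setminus I$.

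The polar angles of the $i$-th arc fill an interval that converges to
$J_i=(\vartheta_i^*-\pi/2,\vartheta_i^*+\pi/2)\subset J$. The $J_i$ are disjoint,
since $\varphi$ is monotone. By \eqref{sector}, the set of $\varphi\in J$ with
$|X|\ge M$ has measure at most $C/M^2$. As $M$ is arbitrary, the $J_i$ tile $J$.
Thus $\beta=N\pi$ and $\vartheta_i^*=i\pi$, and $N\ge1$ by
Lemma~\ref{blowupset}.
\end{proof}

For $0\le i\le N$, let $\theta_i=i\pi+b_i$ be the normal angle at the point with
polar angle $i\pi$, and let $d_i$ be the value of $|X|$ there. Then
$b_i,d_i\to0$. The $i$-th \emph{sheet} is the part of $\hat I$ where
$|\theta-i\pi|\le\pi/2$. It is a convex graph
\[
X=y\,\bn(i\pi+\pi/2)-u_i(y)\,\bn(i\pi),\qquad u_i(0)=-d_i,\quad
u_i'=\tan(\theta-i\pi),\quad u_i''\ge k .
\]
For $1\le j\le N$, sheets $j-1$ and $j$ meet at the \emph{tip}
$c_j=(j-\frac12)\pi$. Put $R_j=H(c_j)$ and $R=\min R_j$. Then $R\to\infty$ and
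$R_j=o(e^\tau)$.

The $j$-th \emph{loop} is the arc $\theta_{j-1}\le\theta\le\theta_j$. With its
chord it bounds a convex region. The width of this region at distance
$x\in[0,R_j]$ from the chord is $v_j(x)=-u_{j-1}(x)-u_j(-x)$. This function is
concave and nonnegative, and by \eqref{sector}
\begin{equation}\label{loop}
v_j(0)=d_{j-1}+d_j,\qquad v_j'(0)=\tan b_j-\tan b_{j-1},\qquad
\int_0^{R_j}v_j=\frac\pi2+o(1).
\end{equation}
Each $u_i$ lies above its tangent at $0$, and $v_j\ge0$. So $u_i=o(1+|y|)$ on the
loops. On the two remaining half sheets $|u_i|\le o(1)+|y|/9$, by the choice of
$\delta$. Therefore
\begin{equation}\label{Xy}
y^2\le|X|^2\le1+\tfrac87y^2\ \text{ everywhere},\qquad
|X|^2=y^2+o(1+y^2)\ \text{ on the loops}.
\end{equation}
At both ends of every sheet, $|y|\ge R$. Each half sheet turns by less than
$2\pi/3$, so the arc length from $\theta_i$ to a point with coordinate $y$ is at
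most $C(1+|y|)$.

We measure the bending of the sheets by
\[
Z(\tau)=\max_{\hat I}\,k\,e^{-|X|^2/8},\qquad
V(\tau)=\sup_{\sigma\ge\tau}Z(\sigma).
\]
Both tend to $0$, by Lemma~\ref{flat} and $k\le3|X|$.

\begin{lemma}\label{Zlemma}
We have $k(c_j)\ge c/R_j-CZ$ and $e^{-\tau}+e^{-R^2/3}\le CZ$. For
$\tau\ge\tau_0$ and $\tau_0$ large,
\begin{equation}\label{Zdecay}
Z(\tau)\le\max\Big\{Z(\tau_0)\,e^{-0.7(\tau-\tau_0)},\
\sup_{[\tau_0,\tau]}3R\,e^{-(R-25)^2/8}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $ce^{-\tau}\le k(\theta_i)\le2Z$, we have $e^{-\tau}\le CZ$ and
$\hat k(\theta_i)\le CZ$. The $j$-th loop turns by $\pi+o(1)$ in length at most
$CR_j$, so $k\ge c/R_j$ somewhere on it. Applying \eqref{twopoint} to $\hat k$ on
the half sheet containing that point gives the bound for $k(c_j)$. Taking $R_j=R$
and using \eqref{Xy} gives $Z\ge(c/R)e^{-R^2/7}\ge e^{-R^2/3}$.

Suppose $k\ge1/5$ at some point of sheet $i$. As $\hat k(\theta_i)\to0$,
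\eqref{twopoint} shows that $k\ge1/11$ from that point onwards, moving along the
sheet away from $\theta_i$. Since $k\to0$ at the ends of $\hat I$, we reach a
tip, and we do so within arc length $25$. So $|X|\ge R-25$ at the given point.
The same holds at the ends of $\hat I$. At all these points
$ke^{-|X|^2/8}\le3Re^{-(R-25)^2/8}$.

At an interior maximum of $q=\log k-|X|^2/8$ we have $k'=H'/4$ and
$k''\le H''/4$. So by \eqref{normalized},
\[
q_\tau=k(k''+k)-1-\tfrac14\big(H(H-k)+H'(H'-k')\big)
\le k^2-\tfrac34-\tfrac14H^2-\tfrac3{16}H'^2 .
\]
This is less than $-0.7$ if $k<1/5$. The maximum principle gives \eqref{Zdecay}.
\end{proof}

Next we express the angles $b_i$ through the fluxes at the tips. Put
\[
G_j(\tau)=\frac1{\sqrt{2\pi}}\int_\tau^\infty(k\rho)(c_j,\sigma)\,d\sigma
\quad(1\le j\le N),\qquad G_0=G_{N+1}=0,\qquad G=\sum_jG_j .
\]
The integrals converge, by \eqref{mono} with $f=(\theta-c_j)_+$.

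\begin{lemma}\label{angles}
On sheet $i$ we have $|\theta-\theta_i|\le CZe^{y^2/6}$. Moreover $d_i\le CV$ and
$b_i=G_i-G_{i+1}+O(V)$.
\end{lemma}

\begin{proof}
By \eqref{Xy}, $k\le2Ze^{y^2/7}$, and integration in $s$ gives the first claim.
By \eqref{radial},
$d_i=\int_\tau^\infty e^{\tau-\sigma}k(\theta_i,\sigma)\sec b_i\,d\sigma\le CV$.

On sheet $i$ let $\xi=\langle X,\bn(\theta_i+\pi/2)\rangle$ and
$\zeta=\langle X,\bn(\theta_i)\rangle$. Then $|X|^2=\xi^2+\zeta^2$,
$\xi_s=\cos(\theta-\theta_i)$ and $|\zeta_s|\le|\theta-\theta_i|$. Hence
$|\zeta|\le CVe^{y^2/5}$. Also $\xi=y+o(1+|y|)$, so
\[
|\rho-e^{-\xi^2/2}\xi_s|\le e^{-\xi^2/2}\big(|\zeta|+|\theta-\theta_i|\big)
\le CVe^{-y^2/5}\le CVe^{-|X|^2/6}.
\]
The integral of $e^{-\xi^2/2}\xi_s$ over the sheet is
$\sqrt{2\pi}+O(e^{-R^2/3})$. By \eqref{gauss} and Lemma~\ref{Zlemma},
\[
\mu(\text{sheet }i)=\sqrt{2\pi}+O(V),\qquad
\int_{\text{sheet }i}|\theta-\theta_i|\,d\mu=O(V).
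\]
Integrating \eqref{mono} with $f=1$ now gives
$\int_\tau^\infty\!\int(H-k)^2d\mu\,d\sigma=O(V)$. For $f=(\theta-c_j)_+$, where
$0\le j\le N$ and $c_0=-\pi/2$, we have
\[
\int f\,d\mu=\sqrt{2\pi}\sum_{i\ge j}(i\pi-c_j+b_i)+O(V).
\]
Integrating \eqref{mono} from $\tau$ to $\infty$ yields
$\sum_{i\ge j}b_i=G_j+O(V)$.
\end{proof}

\section{Rate of Blow-up}

We first show that the error $V$ is negligible. The alternative in the proof is
in the spirit of Merle and Zaag \cite{MZ}.

\begin{lemma}\label{neutral}
We have $V=o(G)$ and $0\le-\dot G\le e^{-c/G}$.
\end{lemma}

\begin{proof}
The function $E=G+V$ is nonincreasing, and $|b_i|+d_i\le CE$. By \eqref{loop} and
concavity, $1\le CER_j^2$. Also $v_j''\le-ce^{-\tau}$ by \eqref{kH}, so
$0\le v_j(R_j)\le CER_j-ce^{-\tau}R_j^2$. Thus
$E\ge ce^{-\tau}R_j\ge ce^{-\tau}E^{-1/2}$, that is,
\begin{equation}\label{Elower}
E\ge ce^{-2\tau/3}.
\end{equation}
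From $R^2\ge c/E$ and $(k\rho)(c_j)\le3R_je^{-R_j^2/2}$ we get
$-\dot G\le e^{-c/E}$. Together with \eqref{Zdecay}, this gives for large
integers $l$
\[
V(l+1)\le e^{-0.7}V(l)+E(l)^2,\qquad G(l+1)\ge G(l)-E(l)^2 .
\]
If $V(l)>G(l)$ for all large $l$, then $E=O(e^{-0.69\tau})$, contrary to
\eqref{Elower}. So $V(l)\le G(l)$ for arbitrarily large $l$. For such $l$,
\[
\frac{V(l+1)}{G(l+1)}\le\frac{e^{-0.7}\,V(l)/G(l)+4G(l)}{1-4G(l)} .
\]
Hence $V(l)\le G(l)$ persists, and the ratio tends to $0$. Since $V$ and $G$ are
monotone and $G(l+1)/G(l)\to1$, we conclude that $V=o(G)$ and $E\le2G$.
\end{proof}

\begin{proposition}\label{rate}
As $\tau\to\infty$,
\[
R_j^2\sim2\log\tau,\qquad
b_i=\Big(i-\frac N2+o(1)\Big)\frac{\pi}{2\log\tau},\qquad
Z\le\tau^{-1/4+o(1)} .
\]
\end{proposition}

\begin{proof}
Let $\Delta_j=2G_j-G_{j-1}-G_{j+1}$ and $\Delta=\max\Delta_j$. By
Lemmas~\ref{angles} and~\ref{neutral}, $v_j(0)=o(G)$ and $v_j'(0)=\Delta_j+o(G)$.
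So \eqref{loop} and concavity give
\begin{equation}\label{wedge}
(\Delta_j+o(G))\,R_j^2\ge\pi-o(1).
\end{equation}
In particular $\Delta_j\ge-o(G)$. Inverting the second difference, we find
\[
G_j=\sum_l\Gamma_{jl}\Delta_l,\qquad
\Gamma_{jl}=\frac{\min(j,l)\,(N+1-\max(j,l))}{N+1}>0 .
\]
Put $\omega_l=\sum_j\Gamma_{jl}=l(N+1-l)/2$, whose second difference
$2\omega_l-\omega_{l-1}-\omega_{l+1}$ is $1$. Then $G=\sum\omega_l\Delta_l$.
Define
\[
\underline q=\min_j\frac{G_j}{\omega_j},\qquad
\bar q=\frac{\sum G_j}{\sum\omega_j}.
\]
The preceding formulas show that
$cG\le\underline q\le\bar q\le\Delta\le2G$.

\smallskip\emph{Lower bound for the angles.}
At an index $j$ realizing $\underline q$ we have $\Delta_j\le\underline q$. So
$R_j^2\ge(\pi-o(1))/\underline q$ by \eqref{wedge}. Thus, almost everywhere,
\[
-\frac{d\underline q}{d\tau}\le
\exp\Big(-\frac{\pi-o(1)}{2\underline q}\Big).
\]
For each $\eta\in(0,1)$, the derivative of $\exp((1-\eta)\pi/2\underline q)$ is
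therefore eventually at most $1$. Hence
\begin{equation}\label{lower}
\underline q\ge\frac{\pi-o(1)}{2\log\tau}.
\end{equation}

\smallskip\emph{Length of the loops.}
By Lemma~\ref{neutral}, $dG^{-3}/d\tau\le3$. So
$\tau_0=\tau-G(\tau)^{-2}\to\infty$ and $G(\tau_0)\sim G(\tau)$. On
$[\tau_0,\tau]$ each of the decreasing functions $G_j$ then changes by $o(G)$.
By \eqref{wedge}, $R^2\ge(\pi-o(1))/\Delta(\tau)$ on this interval. Now
\eqref{Zdecay} gives
\begin{equation}\label{Zsharp}
Z\le\exp\Big(-\frac{\pi-o(1)}{8\Delta}\Big).
\end{equation}
Fix $\eta\in(0,1)$ and let $x_\eta=\sqrt{(1-\eta)\pi/\Delta}$, which is less than
$R$. By \eqref{Xy} and \eqref{Zsharp}, $k\le e^{-c\eta/\Delta}$ on the part of
any loop with $|y|\le x_\eta$. So the slopes change by $o(G)$ there, and
$v_j(x_\eta)=(\Delta_j+o(G))x_\eta$. Concavity gives
$\int v_j\ge\frac12R_jv_j(x_\eta)$. Using \eqref{loop} and \eqref{wedge}, and
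letting $\eta\to0$, we obtain
\begin{equation}\label{length}
R_j^2\sim\pi/\Delta\qquad\text{for any }j=j(\tau)\text{ with }
\Delta_j\sim\Delta .
\end{equation}

\smallskip\emph{Upper bound for the angles.}
Take $j$ with $\Delta_j=\Delta$. Then $|X(c_j)|^2\sim\pi/\Delta$ by \eqref{Xy}
and \eqref{length}. Also $k(c_j)\ge c\sqrt G$ by Lemmas~\ref{Zlemma}
and~\ref{neutral}. Consequently
\[
-\frac{d\bar q}{d\tau}\ge c\,(k\rho)(c_j)\ge
\exp\Big(-\frac{\pi+o(1)}{2\Delta}\Big)\ge
\exp\Big(-\frac{\pi+o(1)}{2\bar q}\Big).
\]
So the derivative of $\exp((1+\eta)\pi/2\bar q)$ is eventually at least $1$, and
$\bar q\le(\pi+o(1))/(2\log\tau)$.

Now $\bar q$ is a fixed weighted mean of the numbers $G_j/\omega_j$, and their
minimum satisfies \eqref{lower}. So all of them are asymptotic to
$\pi/(2\log\tau)$, and therefore so is every $\Delta_j$. The proposition follows
from \eqref{length}, \eqref{Zsharp}, Lemma~\ref{angles} and
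$\omega_i-\omega_{i+1}=i-N/2$.
\end{proof}

We now finish the proof of the Singularity Theorem, beginning with the curvature.
Fix $\theta\in((j-1)\pi,j\pi)$. After division by $R_j$, the $j$-th loop
converges to the unit segment in the direction $\bn(c_j)$. So
$H(\theta,\tau)\sim R_j|\sin\theta|$, which means
\[
h(\theta,T-r)\sim2|\sin\theta|\sqrt{r\Lambda(r)}\qquad(r\to0).
\]
Since $h_t=-\kappa$, \eqref{harnack} gives, for fixed $\eta\in(0,1)$,
\[
\frac{h(\theta,T-r-\eta r)-h(\theta,T-r)}{(1+o(1))\,\eta r}\le\kappa(\theta,T-r)
\le\frac{h(\theta,T-r)-h(\theta,T-r+\eta r)}{(1-o(1))\,\eta r}.
\]
Letting $r\to0$ and then $\eta\to0$ yields
$\kappa(\theta,T-r)\sim|\sin\theta|\sqrt{\Lambda(r)/r}$.

Off $\Sigma$ the curvature stays bounded. So the functions
$f=(\kappa+C_0)\sqrt{r/\Lambda(r)}$ converge on a dense set to the continuous
limit stated in (II). They satisfy $f''+f\ge0$, so locally $f/\cos(\theta-a)$ is
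a convex function of $\tan(\theta-a)$. The convergence is therefore uniform.

It remains to find the shape of the limit curve. Write the outer half of sheet
$N$, without normalization, as the convex graph $U(x,t)=e^{-\tau}u_N(e^\tau x)$
over a fixed interval $[0,x_1]$. With $\vartheta=\arctan U_x$, the flow reads
$U_t=\vartheta_x\ge0$. We have $\vartheta\to0$ as $(x,t)\to(0,T)$. Indeed,
$\vartheta$ is increasing in $x$, $\vartheta(0,t)=b_N\to0$, and
$\vartheta(x,T)\to0$ as $x\to0$.

Given a small $x_0$, choose $t$ so that $e^\tau x_0=\frac12\sqrt{\log\tau}$. Then
$\log\tau\sim\Lambda(x_0)$ and $T-t=2x_0^2/\log\tau$. For $0\le x\le2x_0$,
Lemma~\ref{angles} and Proposition~\ref{rate} give
$|\vartheta(x,t)-b_N|\le\tau^{-1/12+o(1)}$. Hence
$U(x,t)=b_Nx+o(b_Nx_0)$, where $b_N$ is evaluated at this time $t$. Moreover
\[
\int_{x_0/2}^{2x_0}|U(x,T)-U(x,t)|\,dx
=\int_t^T\big(\vartheta(2x_0,t')-\vartheta(x_0/2,t')\big)\,dt'
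=o(T-t)=o(b_Nx_0^2).
\]
So the convex functions $z\mapsto U(zx_0,T)/(b_Nx_0)$ converge to $z$ in
$L^1(1/2,2)$, and hence at $z=1$. That is,
\[
U(x_0,T)\sim\frac{N\pi}{4}\,\frac{x_0}{\Lambda(x_0)} .
\]
The outer half of sheet $0$ is treated in the same way, with $-b_0$ in place of
$b_N$. The two arcs leave in the directions $-\bn(\pi/2)$ and $\bn(N\pi+\pi/2)$,
and bend towards $-\bn(0)$ and $-\bn(N\pi)$ respectively. This gives the
statement about the parity of $N$. The Singularity Theorem and part (b) are
proved.

\section{General Perturbation}

\begin{proposition}\label{generic}
The locally convex curves satisfying {\rm(II)} form an open set. It is dense if
$m\ge2$.
\end{proposition}

\begin{proof}
Let $\gamma_0$ be a limit of curves that shrink to points at times $T_l$. Then
$T_l\to T_*=A(\gamma_0)/2m\pi$, and $T_*\ge T$ by continuous dependence.
Proposition~\ref{typeI} and \eqref{harnack} bound their curvatures by
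$C/\sqrt{t(T_l-t)}$, with $C$ independent of $l$. In the limit
$\kappa\le C/\sqrt{t(T-t)}$, which excludes (II). This proves openness.

Now let $m\ge2$, and let $h$ shrink to $p$. For small $\eta>0$,
\eqref{areadiff} and the intermediate value theorem provide $a\in(-1,1)$ such
that $h(\cdot,0)+\eta(\cos(\theta/m)+a)$ has the same area as $h(\cdot,0)$.
Suppose that the solution $\tilde h$ with this initial value shrinks to a point
$\tilde p$. It does so at the same time $T$. For every sufficiently small vector
$e$, the solution $\tilde h+\langle e,\bn\rangle$ initially meets $h$ at exactly
two points, transversally. So their difference has at most two zeros for all
$t<T$. But it converges to $\langle\tilde p+e-p,\bn\rangle$, which changes sign
$2m\ge4$ times if we choose $e\ne p-\tilde p$. Hence $\tilde h$ satisfies (II).
\end{proof}

This proves (d), and it shows that $\cK$ is open in $\cX$. The next lemma is a
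form of the stability of the $m$-circle; compare \cite{W}.

\begin{lemma}
$\cC$ is open in $\cX$.
\end{lemma}

\begin{proof}
Let $1+v$ have period $P$ and area $m\pi$, with $|v|\le\eta$. The area condition
says $2\av v=\av v'^2-\av v^2$. Since $(\av v)^2\le\eta|\av v|$, Wirtinger's
inequality gives $\av v^2\le(m^2/n^2+O(\eta))\av v'^2$. As $m^2/n^2<1/2$, we may
fix $\eta<\max\hmn-1$ so small that
\[
\cF(1+v)\ge\av v-(\tfrac12+\eta)\av v^2
=\tfrac12\av v'^2-(1+\eta)\av v^2\ge c\,\|v\|_\infty^2 .
\]
Suppose a solution, scaled to area $m\pi$, satisfies $\|v\|_\infty<\eta$ and
$\cF<c\eta^2$ at some time. Both inequalities then persist. The area cannot
vanish before $T$, because $h$ would vanish with it. So $h>0$ up to $T$, and the
curve lies in $\cC$ by Lemma~\ref{symmetric}. Every solution in $\cC$ eventually
satisfies these two open conditions.
\end{proof}

The last proposition completes the proof of (c).

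\begin{proposition}
Every curve in $\cS$ is a limit of curves in $\cC$, and also of curves in $\cK$.
\end{proposition}

\begin{proof}
Write $h_*=\hmn$, and let $B$ be the closure of the smooth $P$-periodic functions
in $C^{2,1/2}$. The equation $H_\tau=H-1/(H''+H)$ preserves the condition
$A=m\pi$. Its time one map $\Phi$ is $C^1$ near $h_*$ in $B$ \cite{An2}, and
$D\Phi(h_*)=e^L$, where $Lw=h_*^2(w''+w)+w$. The operator $L$ is symmetric for
$(w,\tilde w)=\av(w\tilde w/h_*^2)$, and $Lh_*=2h_*$, $Lh_*'=0$.

The entropy $\cF$ is critical at $h_*$, with Hessian $-(Lw,w)$ on $h_*^\perp$.
Let $\psi=1-\ell h_*\in h_*^\perp$. Since
$h_*+\varepsilon=(1+\varepsilon\ell)h_*+\varepsilon\psi$, \eqref{second} says
that $(L\psi,\psi)>0$. So the second eigenvalue $\lambda$ of $L$ is positive. As
$h_*'$ has two zeros per period, Sturm-Liouville theory shows that the third
eigenvalue is $0$. Let $\chi$ be the unit eigenfunction for $\lambda$. We have
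$(\psi,\chi)\ne0$, and we choose the sign of $\chi$ to make this positive.

Then $(Lw,w)>0$ on the segment from $\psi$ to $\chi$. So this segment has a
convex neighbourhood $\mathcal N\subset B$ such that $\cF(h_*+xw)<\cF(h_*)$ for
$w\in\mathcal N$ and $0<|x|<x_*$, with some $x_*>0$. None of these curves lies in
$\cS$. The smooth ones form a connected set for each sign of $x$, and these two
sets contain dilates of outward and inward parallel curves respectively. Since
$\cC$ and $\cK$ are open, (a) and (b) give, for smooth $w\in\mathcal N$,
\begin{equation}\label{sides}
h_*+xw\in\cC\ \ (0<x<x_*),\qquad h_*+xw\in\cK\ \ (-x_*<x<0).
\end{equation}

Decompose $w=zh_*+x\chi+w^\perp$ orthogonally. Choose an equivalent norm on $B$
with $\|e^Lw^\perp\|\le e^{\lambda/3}\|w^\perp\|$, and choose $\eta$ so that
$\mathcal N$ contains the ball of radius $3\eta$ about $\chi$. Let $H_1,H_2$ have
area $m\pi$ and lie in a neighbourhood $\mathcal U$ of $h_*$, and put
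$w=H_2-H_1$. As $\mathcal U$ shrinks, $z=o(\|w\|)$ by \eqref{areadiff}, and
$\Phi(H_2)-\Phi(H_1)=e^Lw+o(\|w\|)$. So for small $\mathcal U$, the map $\Phi$
preserves the cone condition $\|w^\perp\|<\eta|x|$ and multiplies $x$ by a factor
between $e^{\lambda/2}$ and $e^{2\lambda}$.

Now take a curve $h\in\cS$, normalized so that $A=m\pi$ and $H(\tau)\to h_*$.
Along the linearized equation $w_\tau=k^2(w''+w)+w$, the quantity
$e^{-2\tau}\av(w/k)$ is constant. Its solution operator has dense range in $L^2$,
by backward uniqueness for the adjoint equation. So for large $\tau_1$ there is a
smooth solution $w$ with $\av(w/k)=0$ that is as close to $\chi$ in $L^2$ at time
$\tau_1$ as we please. By parabolic regularity, $w(\tau_1+1)$ is close to
$e^\lambda\chi$ in $B$.

Let $H_a$ be the solution starting from $h+a\,w(0)$, scaled to area $m\pi$. For
small $a\ne0$, the difference $H_a-H$ satisfies the cone condition at time
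$\tau_1+1$, and its coordinate $x$ has the sign of $a$. Iterating $\Phi$, we
reach a time at which $x_2\le|x|\le e^{2\lambda}x_2$, for a fixed small $x_2>0$.
This time tends to infinity as $a\to0$, so $\|H-h_*\|=o(|x|)$ there. Thus
$(H_a-h_*)/x\in\mathcal N$. By \eqref{sides}, the perturbed curve lies in $\cC$
for small $a>0$ and in $\cK$ for small $a<0$.
\end{proof}

{\em Remark.\/} We have not determined which integers $N_I$ occur without
symmetry. Local convexity is used throughout, by way of \eqref{harnack}, and we
make no claim about curves with inflection points. The formal analysis in
\cite{A+} suggests that other rates occur for them.

\end{document}
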